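\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Zt}{\mathbb Z_{\mathrm{tr}}}
\newcommand{\kb}{{\bar k}}
\newcommand{\DM}{DM^{\mathrm{eff}}}
\newcommand{\PST}{\mathrm{PST}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\ze}{z_{\mathrm{equi}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}
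\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\title{Galois descent for motivic homology\\ and the $p$-part of Kato's conjecture over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kelly and Saito showed that over a finite field of characteristic $p$, weight homology measures the difference between motivic and \'etale motivic homology after $p$ is inverted. We prove an integral version for all effective motives, and we determine exactly which perfect fields satisfy the underlying descent theorem. We deduce Kato's conjecture for smooth proper varieties over finite fields, including its $p$-part, in all degrees. We also compute the Kato homology of singular varieties. Resolution of singularities is not used.
\end{abstract}

\section{Introduction}

Let $k$ be a perfect field of exponential characteristic $p$, and let $G=\Gal(\kb/k)$.

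\subsection*{Previous results}

The main theorem of Kelly and Saito \cite[Thm.~4.2]{KS} compares the motivic homology $H^M_i(C)$ of a motive $C$ with its \'etale motivic homology. The two agree if $k$ is algebraically closed. If $k$ is finite and $C$ is geometric, they fit into a long exact sequence with the weight homology of $C$. The coefficients are $\Z[1/p]$, or $\Z/n$ with $n$ prime to $p$.

Their proof over finite fields rests on the prime-to-$p$ part of a conjecture of Kato. For $X$ of finite type over a finite field, $KH_a(X,\Z/n)$ is the homology in degree $a$ of Kato's complex
\[
\cdots\to\bigoplus_{x\in X_{(a)}}H^{a+1}_\et(k(x),\Z/n(a))\to\cdots\to\bigoplus_{x\in X_{(0)}}H^1_\et(k(x),\Z/n).
\]
Here $\Z/n(a)=\mu_m^{\otimes a}\oplus W_r\Omega^a_{\log}[-a]$ for $n=mp^r$ with $p\nmid m$. Kato conjectured that $KH_a(X,\Z/n)=0$ for $a>0$ if $X$ is smooth and proper \cite[Conj.~0.3]{Ka}.

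Surfaces were treated in \cite{CTSS,Ka}, and degrees $a\le3$ with divisible coefficients in \cite{CT,Suw}. Jannsen \cite{J} and Jannsen--Saito \cite{JS} proved the conjecture assuming resolution of singularities. Kerz and Saito \cite{KeS} proved it unconditionally for $n$ prime to $p$, using Gabber's alterations and Deligne's theory of weights. For the $p$-part, the best unconditional result I know is the range $a\le4$ \cite{JS,KeS}. (There is a recent preprint \cite{Ti} on resolution in positive characteristic. I have not checked it and do not use it.)

\subsection*{New results}

Write $\DM(k)$ for the category of unbounded effective motives with \emph{integral} coefficients. \'Etale motives with $\Z/p$-coefficients vanish in characteristic $p$, so an integral theorem needs a different target. Following Geisser's Galois--Suslin homology \cite{G3}, for a motivic complex $C$ we use
\[
H^M_i(C)=H_i(C(k))\longrightarrow H^\Gal_i(C):=H^{-i}(G,C(\kb)).
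\]
If $C$ is $\Z[1/p]$-linear and $k$ has finite cohomological dimension, this is the map to \'etale motivic homology studied in \cite{KS}, because the \'etale sheafification of $C$ is then $\A^1$-local (see \cite[1.1.2]{ABV}).

Let $L\pi_0$ be the projection of Ayoub and Barbieri-Viale onto motives of dimension zero \cite{ABV}. In Section~\ref{s:prelim} we use it to define weight homology $H^W_i(C,A)$ for all $C\in\DM(k)$ and all abelian groups $A$, extending the definition in \cite{KS}.

Say that $k$ has \emph{index one} if every smooth geometrically connected $k$-variety has a zero-cycle of degree one. Finite fields have index one by the Lang--Weil estimates. So do their algebraic extensions, and so do all perfect pseudo-algebraically closed (PAC) fields.

\begin{main}\label{A}
For a perfect field $k$ the following are equivalent.
\begin{enumerate}
\item[(i)] $k$ has index one.
\item[(ii)] For every $C\in\DM(k)$ with $L\pi_0C=0$, the map $H^M_i(C)\to H^\Gal_i(C)$ is bijective for all $i$.
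\end{enumerate}
\end{main}

\begin{main}\label{B}
Let $k$ be finite, or more generally a perfect field of index one with a fixed isomorphism $G\cong\hat\Z$. For every $C\in\DM(k)$ there is a natural long exact sequence\footnote{In the arXiv version of \cite{KS}, the third term for $\Z[1/p]$-coefficients is printed with index $i+1$. The unit motive shows that it should be $i+2$.}
\[
\cdots\to H^M_i(C)\to H^\Gal_i(C)\to H^W_{i+2}(C,\Q/\Z)\to H^M_{i-1}(C)\to\cdots.
\]
For every $n\ge1$, possibly divisible by $p$, there is a natural long exact sequence
\[
\cdots\to H^M_i(C/n)\to H^\Gal_i(C/n)\to H^W_{i+1}(C,\Z/n)\to H^M_{i-1}(C/n)\to\cdots.
\]
\end{main}

Theorem~\ref{B} removes the inversion of $p$ and the compactness assumption from the theorem of Kelly and Saito. It also applies to pseudo-finite fields. Its proof does not use Kato's conjecture, which instead becomes a consequence.

\begin{main}[Kato's conjecture over finite fields]\label{C}
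Let $X$ be smooth, proper and connected of dimension $d$ over a finite field. For every $n\ge1$,
\[
KH_0(X,\Z/n)\cong\Z/n,\qquad KH_a(X,\Z/n)=0\quad\text{for all }a>0.
\]
Hence $CH^d(X,i;\Z/n)\to H^{2d-i}_\et(X,\Z/n(d))$ is bijective for all $i\ge0$.
\end{main}

The last theorem treats singular schemes. We write ${}^\vee$ for the Pontryagin dual. What is new is again the case $p\mid n$; compare \cite[Cor.~4.3]{KS} and \cite{KeS}.

\begin{main}\label{D}
Let $k$ be finite, let $X$ be separated of finite type over $k$, and let $n\ge1$.
\begin{enumerate}
\item[(1)] There are isomorphisms of finite groups $KH_a(X,\Z/n)\cong H^W_a(M^c(X),\Z/n)$. For proper $X$, these groups are naturally isomorphic to $H^a_\cdh(X,\Z/n)^\vee$.
\item[(2)] The groups $CH_0(X,i;\Z/n)$ are finite, and there is a long exact sequence
\[
\cdots\to CH_0(X,i;\Z/n)\to H^{i+1}_c(X_\et,\Z/n)^\vee\to H^W_{i+1}(M^c(X),\Z/n)\to\cdots.
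\]
\item[(3)] (Hasse principle.) Every finitely generated field $K/k$ of transcendence degree $d\ge1$ has a normal projective model $X'$ for which the residue map
\[
H^{d+1}_\et(K,\Z/n(d))\to\bigoplus_{x\in X'_{(d-1)}}H^d_\et(k(x),\Z/n(d-1))
\]
is injective.
\end{enumerate}
\end{main}

Kato's conjectures in mixed characteristic are not treated here.

\subsection*{Method}

The idea of studying the part of a motive killed by $L\pi_0$ comes from \cite{KS}, where it is credited to Kahn. Our argument follows the pattern of Suslin and Voevodsky \cite{SV}, who compute Suslin homology over an algebraically closed field by a rigidity theorem. Their rigidity theorem uses the fact that multiplication by $n$ on a generalized Jacobian is an \'etale cover, which requires $p\nmid n$.

We use instead the \emph{trace} map from a Weil restriction of the Jacobian. It is smooth with geometrically connected fibres in every characteristic. Accordingly, we replace \'etale covers by smooth maps whose fibres have a geometrically connected component. Section~\ref{s:covers} shows that $L\pi_0$ kills every presheaf with transfers that is locally zero for these covers. Section~\ref{s:rigid} shows that the obstruction to Galois descent comes from dimension zero, up to such presheaves. Together these give Theorem~\ref{A}.

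\section{Preliminaries}\label{s:prelim}

Schemes are separated and of finite type over $k$, except for evident limits and base changes. Connected schemes are non-empty. Complexes are indexed homologically and may be unbounded. We put $C/n=C\otimes^L\Z/n$.

\subsection*{Motives}

Let $\Cor$ be the category of smooth $k$-schemes and finite correspondences, and $\PST$ the category of presheaves with transfers \cite{V1,MVW}. We extend presheaves to filtered colimits of smooth algebras by taking colimits, and we define $F(X_\kb)$ in the same way.

The category $\DM(k)$ is the quotient of $D(\PST)$ by the localizing subcategory generated by the Nisnevich-locally acyclic complexes and the cones of $\Zt(X\times\A^1)\to\Zt(X)$. Call a complex \emph{homotopy invariant} if its homology presheaves are. The Suslin complex $\Sing C=\Tot C(-\times\Delta^\bullet)$ is homotopy invariant, and it is isomorphic to $C$ in $\DM(k)$.

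By Voevodsky's theorem \cite[\S3.2]{V1}, the map from a homotopy invariant complex to its motivic localization is a Nisnevich-local quasi-isomorphism. So $H^M_i$ and $H^\Gal_i$ can be computed on any homotopy invariant representative. For any scheme $X$ we put $M(X)=\Sing\Zt(X)$ and $M^c(X)=\Sing\ze(X,0)$.

\subsection*{The functors $L\pi_0$ and $W$}

Let $\Cor_0\subset\Cor$ be the full subcategory of finite \'etale schemes. For smooth $X$, let $\pi_0X\in\Cor_0$ be its scheme of constants. For $S\in\Cor_0$ we have $\Cor(X,S)=\Cor(\pi_0X,S)$, since both groups are free on the connected components of $X\times S$. Thus $\pi_0\colon\Cor\to\Cor_0$ is left adjoint to the inclusion.

Every complex $C$ has a semi-free resolution, whose terms are direct sums of the projective objects $\Zt(X)$ with $X$ smooth. Applying
\[
\Zt(X)\mapsto\Zt(\pi_0X)\qquad\text{or}\qquad \Zt(X)\mapsto w(X):=\Z[(\pi_0X)(\kb)]_G
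\]
termwise defines $L\pi_0C\in D(\PST)$ and $W(C)\in D(\Z)$, respectively. There is a natural map $C\to L\pi_0C$, and both $L\pi_0$ and $W$ send it to an isomorphism. Both functors factor through $\DM(k)$; see \cite{ABV}, or use $\pi_0(X\times\A^1)=\pi_0X$ and Proposition~\ref{p:neg} below. Define
\[
H^W_i(C,A)=H_i(W(C)\otimes^LA).
\]
For smooth $X$, the complex $W(M(X))=w(X)$ is the free abelian group on the connected components of $X$, placed in degree $0$. By the uniqueness theorem \cite[Thm.~2.3]{KS}, we recover the weight homology of Kelly and Saito when $C$ is geometric and $A$ is a $\Z[1/p]$-module.

We need two formal properties. First, put $C^0(X)=C(\pi_0X)$. The functor $C\mapsto C^0$ is exact, there is a natural map $C^0\to C$, and
\begin{equation}\label{e:const}
L\pi_0(C^0)\cong C^0 .
\end{equation}
Indeed, composing a semi-free resolution of $C|_{\Cor_0}$ with $\pi_0$ gives a semi-free resolution of $C^0$ by sums of objects $\Zt(S)$ with $S\in\Cor_0$. Second, for $S\in\Cor_0$,
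\begin{equation}\label{e:S}
L\pi_0\bigl(C(-\times S)\bigr)\cong(L\pi_0C)(-\times S).
\end{equation}
This holds because $S$ is self-dual in $\Cor$, so that $\Zt(X)(-\times S)=\Zt(X\times S)$, and because $\pi_0(X\times S)=\pi_0X\times S$.

The following dimension-shifting argument will be used twice.

\begin{lem}\label{l:shift}
Let $T$ be $L\pi_0$ or $W(-)/n$. Let $\mathcal N\subset\PST$ be a Serre subcategory closed under direct sums. Suppose that for every $F\in\mathcal N$, every smooth connected $X$ and every $\alpha\colon\Zt(X)\to F$, there is a complex
\[
E=(\cdots\to E_1\to E_0=\Zt(X))
\]
with homology in $\mathcal N$, such that $TE=0$ and $\alpha$ vanishes on the image of $E_1$. Then $TC=0$ for every complex $C$ with homology in $\mathcal N$.
\end{lem}

\begin{proof}
We prove the following by induction on $m\ge0$: if the homology of $C$ lies in $\mathcal N$ and vanishes in negative degrees, then $H_i(TC)=0$ for $i<m$. This is clear for $m=0$. Assume it for $m$.

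Let $F\in\mathcal N$. Summing over all sections of $F$ gives a map $E\to F$ that is surjective on $H_0$, with $TE=0$. Its cone $E'$ has homology in $\mathcal N$, concentrated in degrees $\ge1$. So $H_i(TF)=H_i(TE')=0$ for $i\le m$. The triangle $\tau_{\ge1}C\to C\to H_0C$ now gives the statement for $m+1$.

An arbitrary $C$ is the homotopy colimit of its truncations $\tau_{\ge-m}C$, and $T$ commutes with direct sums. The lemma follows.
\end{proof}

\subsection*{Fields of index one}

\begin{lem}\label{l:index}
If $k$ has index one, so does every algebraic extension of $k$. Moreover $H^j(G,N)=0$ for all $j\ge3$ and all discrete $G$-modules $N$.
\end{lem}

\begin{proof}
It suffices to treat a finite extension $k'$ and an affine smooth geometrically connected $X/k'$. The Weil restriction $R=\Res_{k'/k}X$ has a zero-cycle of degree one. Extend it to $k'$ and push it forward along $R_{k'}\to X$.

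Applying this to Severi--Brauer varieties gives $\mathrm{Br}(k')=0$ for all finite $k'/k$. So $G$ has cohomological dimension $\le1$ and strict cohomological dimension $\le2$ \cite[II.3.1, I.3.2]{Se}.
\end{proof}

\section{Covers with connected fibres}\label{s:covers}

In this section $k$ is any perfect field.

\begin{defn}
A \emph{c-cover} is a smooth morphism $Y\to X$ of smooth schemes such that every fibre $Y_x$ contains an open subscheme that is geometrically connected over $k(x)$. Equivalently, every $x\in X$ has a preimage $y$ such that $k(y)/k(x)$ is a regular extension.

A section of a presheaf over $X$ is \emph{negligible} if it vanishes on some c-cover of $X$. A presheaf is \emph{negligible} if all its sections are.
\end{defn}

The class of c-covers is stable under base change and composition, and it contains the Nisnevich covers. Hence the negligible objects of $\PST$ form a Serre subcategory closed under direct sums.

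We will use the following case of \cite[9.7.7]{EGA}. If a morphism of finite type has a geometrically irreducible fibre over a point $t$, then the same holds over a non-empty open subset of $\overline{\{t\}}$.

\begin{lem}\label{l:lift}
Let $Y\to X$ be a c-cover, $T$ a smooth scheme, $Z\to T$ a finite morphism and $Z\to X$ any morphism. There is a c-cover $T'\to T$ such that $Z\times_TT'\to X$ lifts to $Y$.
\end{lem}

\begin{proof}
Fix $t\in T$, put $\kappa=k(t)$, and let $z_1,\dots,z_r$ be the points of $Z$ over $t$. Choose geometrically connected affine open subschemes $V_j\subset Y\times_Xz_j$. The $\kappa$-scheme
\[
R=\prod_j\Res_{k(z_j)/\kappa}V_j
\]
is smooth and geometrically connected. This is true also for inseparable extensions \cite[A.5.9]{CGP}: over $\bar\kappa$, the scheme $R$ is a tower of affine space bundles over a product of base changes of the $V_j$. So $L=\kappa(R)$ is a finitely generated regular extension of $\kappa$. By construction, $V_j$ has a point over the field $k(z_j)\otimes_\kappa L$.

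Since $L/\kappa$ is separably generated, there are a smooth morphism $T_1\to T$ and a point $t_1$ over $t$ with $k(t_1)=L$; one can take $T_1$ \'etale over an affine space over $T$. Let $T_1^h$ be the henselization at $t_1$. Then $Z\times_TT_1^h$ is a disjoint union of henselian local schemes with residue fields $k(z_j)\otimes_\kappa L$. Its closed points lift to $Y$. As $Y\to X$ is smooth, the whole scheme lifts to $Y$.

The lift is defined over an \'etale neighbourhood $T_2$ of $t_1$. After shrinking $T_2$, its fibre over $t$ is connected. This fibre has an $L$-point, so it is geometrically irreducible. The same then holds over a non-empty open subset of $\overline{\{t\}}$. By noetherian induction, the disjoint union of finitely many such $T_2$, for varying $t$, is a c-cover of $T$.
\end{proof}

For a c-cover $Y\to X$, let $Y^m$ be the $m$-fold fibre product over $X$, with $Y^0=X$. Consider the augmented \v Cech complex
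\[
\check C(Y/X)=\bigl(\cdots\to\Zt(Y^2)\to\Zt(Y)\to\Zt(X)\bigr),
\]
with $\Zt(X)$ in degree $0$. Part (a) below adapts Voevodsky's argument for Nisnevich and \'etale covers \cite[6.12]{MVW}.

\begin{lem}\label{l:cech}
{\rm(a)} The homology presheaves of $\check C(Y/X)$ are negligible.

{\rm(b)} $L\pi_0\check C(Y/X)=0$.
\end{lem}

\begin{proof}
(a) Let $c\in\Zt(Y^m)(T)$ satisfy $dc=0$, where $m\ge0$. Let $Z\subset T\times X$ be the image of the support of $c$. It is closed, and finite over $T$. Lemma~\ref{l:lift} gives a c-cover $T'\to T$ and an $X$-morphism $s\colon Z'\to Y$, where $Z'=Z\times_TT'$.

The correspondences supported on $Z'\times_XY^j\subset T'\times Y^j$, for $j\ge0$, form a subcomplex of $\check C(Y/X)(T')$ containing $c|_{T'}$. Push-forward along the closed immersions
\[
Z'\times_XY^j\to Z'\times_XY^{j+1},\qquad(z,y_1,\dots,y_j)\mapsto(z,s(z),y_1,\dots,y_j)
\]
is a contracting homotopy of this subcomplex. So $c|_{T'}$ is a boundary.

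(b) We may assume that $X$ is connected. Choose a connected component $V$ of $Y$ whose generic fibre over $X$ is geometrically connected. Every generic point of $Y^m$ lies over the generic point of $X$. So the smooth map $V\times_XY^m\to Y^m$ has geometrically connected generic fibres, and it induces an isomorphism on $\pi_0$. Hence
\[
L\pi_0\check C(V\times_XY/V)\cong L\pi_0\check C(Y/X).
\]
The complex $\check C(V\times_XY/V)$ is contractible, because $V\times_XY\to V$ has a section.
\end{proof}

\begin{prop}\label{p:neg}
If the homology presheaves of a complex $C$ are negligible, then $L\pi_0C=0$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:shift} with $E=\check C(Y/X)$, where $Y\to X$ is a c-cover killing $\alpha$. Its hypotheses hold by Lemma~\ref{l:cech}.
\end{proof}

\begin{lem}\label{l:generic}
Let $F\in\PST$.
\begin{enumerate}
\item[(a)] The negligible sections form a subpresheaf with transfers $F_{\rm ng}\subset F$.
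\item[(b)] Suppose that $F$ is homotopy invariant. If $\beta\in F(X)$ is negligible on a dense open subscheme of $X$, then $\beta$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Sums of negligible sections are negligible, by taking fibre products of covers. Let $\alpha\in F(X)$ vanish on a c-cover $Y\to X$, and let $c\in\Cor(T,X)$. By Lemma~\ref{l:cech}(a) in degree $0$, there is a c-cover $T'\to T$ such that $c|_{T'}$ lifts to $\Cor(T',Y)$. So $c^*\alpha$ vanishes on $T'$.

(b) The quotient $\bar F=F/F_{\rm ng}$ is a homotopy invariant presheaf with transfers. It has no non-zero negligible sections, because c-covers compose. Voevodsky's injectivity theorem \cite[11.3]{MVW} says that a section of a homotopy invariant presheaf with transfers that vanishes on a dense open subscheme vanishes Zariski-locally. So the image of $\beta$ in $\bar F(X)$ is negligible, hence zero.
\end{proof}

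\section{Rigidity}\label{s:rigid}

For a scheme $D$ over a field $L$, let $H_0^S(D/L)$ be its Suslin homology in degree zero, that is, zero-cycles modulo $\A^1$-homotopy.

\begin{lem}\label{l:trace}
Let $K$ be any field, $D$ a smooth geometrically connected affine curve over $K$, and $x,y\in D(K)$. Let $A\ne0$ be a finite \'etale $K$-algebra. There are a finitely generated regular extension $L/K$ and a zero-cycle on $D_{L\otimes_KA}$ whose push-forward to $D_L$ equals $[x]-[y]$ in $H^S_0(D_L/L)$.
\end{lem}

\begin{proof}
Let $\bar D$ be the regular compactification of $D$, and $D_\infty$ the reduced boundary. Line bundles on $\bar D$ trivialized along $D_\infty$ are classified by a smooth commutative $K$-group scheme $P$. It is an extension of $\mathrm{Pic}_{\bar D/K}$ by $(\Res_{D_\infty/K}\mathbb G_m)/\mathbb G_m$; see \cite[\S\S8.1--8.4]{BLR}. For a separable extension $L/K$, the curve $\bar D_L$ is regular, and the divisor class map is an isomorphism
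\[
H^S_0(D_L/L)\cong P(L)
\]
by \cite[Thm.~3.1]{SV} (see also \cite[7.16]{MVW}).

The morphism $D\to P$, $t\mapsto[t]-[y]$, lands in the identity component $J$ of $P$. So $a=[x]-[y]$ lies in $J(K)$. Consider the trace homomorphism
\[
\Res_{A/K}(J_A)\to J.
\]
Over a separable closure of $K$ it becomes the sum map $J^m\to J$, where $m=\dim_KA$. Its fibre $R$ over $a$ is therefore a form of $J^{m-1}$. In particular, $R$ is smooth and geometrically connected.

Put $L=K(R)$. The generic point of $R$ is an element of $J(L\otimes_KA)$ with trace $a$. Represent it by a zero-cycle on $D_{L\otimes_KA}$. Over a separable closure of $L$, the push-forward of this cycle becomes the sum of its conjugates. So the class of the push-forward in $P(L)$ is $a$.
\end{proof}

\begin{prop}[Rigidity]\label{p:rigid}
Suppose that $k$ has index one. Let $F$ be a homotopy invariant presheaf with transfers such that $F(X_\kb)=0$ for all smooth $X$. Then $F^0\to F$ is injective and its cokernel is negligible.
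\end{prop}

\begin{proof}
Let $X$ be smooth and connected, and write $q\colon X\to\pi_0X=\Spec k_0$. By Lemma~\ref{l:index}, $X$ has a zero-cycle of degree one over $k_0$. It defines $z\in\Cor(\Spec k_0,X)$ with $qz=\mathrm{id}$. So $q^*\colon F^0(X)\to F(X)$ is injective.

Let $\alpha\in F(X)$. We show that $\alpha-q^*z^*\alpha$ is negligible. We may assume that $\dim X\ge1$. Put $X_2=X\times_{k_0}X$, which is smooth and connected, and put
\[
\beta=\mathrm{pr}_1^*\alpha-\mathrm{pr}_2^*\alpha\in F(X_2).
\]
The base change of $z$ along $q$ is a correspondence $\tilde z\colon X\to X_2$ with $\mathrm{pr}_1\tilde z=\mathrm{id}$ and $\mathrm{pr}_2\tilde z=zq$. Thus $\alpha-q^*z^*\alpha=\tilde z^*\beta$. By Lemma~\ref{l:generic}, it suffices to show that $\beta$ is negligible on a dense open subscheme of $X_2$.

Let $K=k(X_2)$, an infinite field. The two projections give $K$-points $x,y$ of the smooth geometrically connected $K$-variety $X\times_{k_0}K\subset X\times_kK$. Both points lie in the base change of any dense affine open subscheme of $X$. By Bertini's theorem \cite[Thms.~1 and 7]{KA}, there is a smooth geometrically connected affine curve $D\subset X\times_{k_0}K$ through $x$ and $y$.

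Choose a finite extension $k'/k$ with $\alpha|_{X_{k'}}=0$. Apply Lemma~\ref{l:trace} with $A=K\otimes_kk'$ to obtain a regular extension $L/K$. The section $\alpha$ defines a homomorphism
\[
Z_0(X\times_kL)=\Zt(X)(L)\to F(L).
\]
It factors through $H_0^S(X_L/L)$, since $F$ is homotopy invariant. It kills all push-forwards of zero-cycles from $X_{k'}\times_kL$, since $\alpha|_{X_{k'}}=0$. Therefore it kills $[x]-[y]$. This means that $\beta$ vanishes in $F(L)$.

Since $L/K$ is finitely generated and regular, we can spread out. We obtain a dense open $U\subset X_2$ and a smooth map $T\to U$ with geometrically irreducible fibres such that $\beta|_T=0$. So $\beta|_U$ is negligible.
\end{proof}

\begin{cor}\label{c:rigid}
Suppose that $k$ has index one. Let $C$ be a homotopy invariant complex such that $C(X_\kb)$ is acyclic for all smooth $X$. If $L\pi_0C=0$, then $C(k)$ is acyclic.
\end{cor}

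\begin{proof}
Apply Proposition~\ref{p:rigid} to each $H_iC$. It shows that the cone of $C^0\to C$ has negligible homology. By \eqref{e:const} and Proposition~\ref{p:neg},
\[
C^0\cong L\pi_0C^0\cong L\pi_0C=0.
\]
Now evaluate at $k$.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem \ref{A}]
(i)$\Rightarrow$(ii). For a discrete $G$-module $N$, let $\Gamma^\bullet(N)$ be the canonical truncation of the continuous cochain complex in cohomological degrees $\le3$. By Lemma~\ref{l:index} it computes $R\Gamma(G,N)$.

Each $\Gamma^j$ is an exact functor that commutes with direct sums. For $j=3$, exactness holds because cocycles form a left exact functor, coboundaries preserve surjections, and the two coincide. Hence $\Tot\Gamma^\bullet$ computes $R\Gamma(G,-)$ on unbounded complexes too. For a complex $C$ of presheaves with transfers, define another one by
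\[
(\Phi C)(X)=\cone\bigl(C(X)\to\Tot\Gamma^\bullet(C(X_\kb))\bigr).
\]

Let $C$ be homotopy invariant with $L\pi_0C=0$. We must show that $(\Phi C)(k)$ is acyclic. We check the hypotheses of Corollary~\ref{c:rigid} for $\Phi C$.

The complex $\Phi C$ is homotopy invariant, since $\Tot\Gamma^\bullet$ preserves quasi-isomorphisms. The complex $(\Phi C)(X_\kb)$ is acyclic, since $C(X_{\kb\otimes_k\kb})$ is termwise the coinduced module of locally constant maps $G\to C(X_\kb)$.

It remains to show that $L\pi_0\Phi C=0$. On additive presheaves $N$ on $\Cor_0$, the functor $N\mapsto\Gamma^j(N(\kb))$ is exact and commutes with direct sums. So it is the tensor product with a flat module over $\Cor_0$. Lazard's theorem for additive categories \cite{OR} says that a flat module is a filtered colimit of representable ones. Our functor is therefore a filtered colimit of evaluation functors $N\mapsto N(S_\lambda)$, with $S_\lambda\in\Cor_0$. Applying this to $N=C(X\times-)$ gives an isomorphism of complexes of presheaves with transfers
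\[
\Gamma^j(C(-_\kb))\cong\colim_\lambda C(-\times S_\lambda).
\]
The functor $L\pi_0$ commutes with filtered colimits, so it kills this complex by \eqref{e:S}. Finally, $\Phi C$ is a finite extension of shifts of $C$ and of these complexes for $0\le j\le3$. So $L\pi_0\Phi C=0$.

(ii)$\Rightarrow$(i). Let $X$ be smooth and geometrically connected. Then $X\to\Spec k$ is a c-cover. Put $C=\Sing\check C(X/k)$. We have $L\pi_0C=0$ by Lemma~\ref{l:cech}(b). The complex $C(\kb)$ is acyclic, since a point of $X(\kb)$ contracts the \v Cech complex. So (ii) gives $H_0^M(C)=0$. But $H^M_0(C)$ is the cokernel of $\deg\colon Z_0(X)\to\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $C$ be homotopy invariant. The fibre of $C\to L\pi_0C$ is homotopy invariant and is killed by $L\pi_0$. So Theorem~\ref{A} gives
\[
(\Phi C)(k)\cong(\Phi L\pi_0C)(k).
\]
By construction, $L\pi_0C$ is represented by a complex $P$ of sums of objects $\Zt(S)$ with $S\in\Cor_0$. Then $N=P(\kb)$ is a complex of permutation modules, with $N^G=P(k)$ and $N_G=W(C)$.

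For a permutation module $N_j$ over $G\cong\hat\Z$ we have $H^1(G,N_j)=0$ and, naturally in $N_j$,
\[
H^2(G,N_j)\cong H^1(G,N_j\otimes\Q/\Z)\cong(N_j)_G\otimes\Q/\Z.
\]
Thus the bounded complex $\cone(N_j^G\to\Gamma^\bullet N_j)$ has cohomology only in degree $2$. Truncating and totalizing, we obtain natural isomorphisms
\begin{equation}\label{e:B}
(\Phi C)(k)\cong W(C)\otimes^L\Q/\Z\,[-2],\qquad(\Phi C)(k)/n\cong(W(C)/n)[-1].
\end{equation}
The second follows from the first, because $\Q/\Z\otimes^L\Z/n\cong\Z/n[1]$. The two long exact sequences are those of the cone defining $\Phi$.
\end{proof}

\section{Kato's conjecture}

From now on $k=\mathbb F_q$, and $n\ge1$ is arbitrary. Let $z_0(X)$ be Bloch's complex, whose homology is $CH_0(X,*)$. Put
\[
Q(X)=\cone\bigl(z_0(X)/n\to\Tot\Gamma^\bullet(z_0(X_\kb)/n)\bigr)[1].
\]
By the localization theorem of Bloch and Levine \cite{Le}, $Q$ has localization triangles.

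We recall two known facts; see \cite[\S\S2, 5]{G2}. First, by Geisser \cite[Thm.~3.1 and \S5]{G1}, the complex $R\Gamma(G,z_0(X_\kb)/n)$ computes the \'etale hypercohomology of $z_0/n$ on $X$, and its $i$-th homology is the finite group $H_c^{i+1}(X_\et,\Z/n)^\vee$. For $X$ smooth of pure dimension $d$, this group is $H^{2d-i}_\et(X,\Z/n(d))$. So there is an exact sequence
\begin{equation}\label{e:les}
\cdots\to H_{i+2}Q(X)\to CH_0(X,i;\Z/n)\to H^{i+1}_c(X_\et,\Z/n)^\vee\to H_{i+1}Q(X)\to\cdots.
\end{equation}
Second, as Jannsen and Saito observed \cite{JS}, there are isomorphisms compatible with proper push-forward
\begin{equation}\label{e:KH}
H_aQ(X)\cong KH_a(X,\Z/n).
\end{equation}
Indeed, for $x\in X_{(a)}$, the map from motivic to \'etale cohomology of $k(x)$ with coefficients $\Z/n(a)$ is bijective in degrees $\le a$ \cite{GL1,GL2,V3}. Its source vanishes in degrees $>a$, and its target in degrees $>a+1$. So the niveau spectral sequence of $Q$ has a single row. By \cite{JSS} this row is Kato's complex, up to sign.

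\begin{proof}[Proof of Theorem \ref{C}]
Poincar\'e duality gives an isomorphism in $\DM(k)$
\[
M(X)\cong C:=\underline{\mathrm{RHom}}(M(X),\Z(d)[2d]).
\]
For smooth proper $X$ this holds integrally and needs no resolution of singularities. Namely, by Atiyah duality and the Thom isomorphism \cite[\S2.4]{CD}, the motive $M(X)$ is dualizable in the stable category $DM(k)$, with dual $M(X)(-d)[-2d]$. By the cancellation theorem \cite{V2}, the functor $\DM(k)\to DM(k)$ is fully faithful.

We have $C(T)=R\Gamma_{\rm Nis}(X\times T,\Z(d))[2d]$. The comparison of motivic cohomology with higher Chow groups \cite[Lecture~19]{MVW} is given by maps of complexes compatible with \'etale pull-back. It therefore identifies $C(k)\to C(\kb)$ with $z_0(X)\to z_0(X_\kb)$, compatibly with the action of $G$. By \eqref{e:B},
\[
Q(X)\cong\bigl((\Phi C)(k)/n\bigr)[1]\cong W(M(X))/n=\Z/n.
\]
The theorem follows from \eqref{e:KH} and \eqref{e:les}.
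\end{proof}

\section{Singular schemes}

We use three further results.
\begin{enumerate}
\item[(T)] Every perfect valuation ring containing $k$ is a filtered union of smooth $k$-subalgebras. This is a form of Temkin's inseparable local uniformization \cite{Te}; see \cite[Prop.~4.1.1]{AD}.
\item[(E)] For smooth $X$ and $i>0$ we have $H^i_\cdh(X,\Z)=0$, and hence $H^i_\cdh(X,\Z/n)=0$. This is the weight zero case of Elmanto--Morrow \cite[Thm.~1.1(5),(9)]{EM}; see also \cite{BEM}.
\item[(S)] For $X$ affine and equidimensional and $k'/k$ algebraic, the inclusion $M^c(X)(k')\to z_0(X_{k'})$ is a quasi-isomorphism. This is Suslin's moving lemma \cite[Thm.~2.1]{Su}, \cite[18.3]{MVW}.
\end{enumerate}
None of them assumes resolution of singularities.

A \emph{test ring} is a perfect henselian valuation ring containing $k$. A \emph{t-cover} is a morphism of schemes that is surjective on $V$-points for every test ring $V$. Such covers are stable under base change and composition.

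\begin{lem}\label{l:tcover}
Every scheme $X$ has a t-cover $Y\to X$ with $Y$ smooth. If $X$ is smooth, $F\in\PST$ vanishes on all test rings and $\alpha\in F(X)$, we can arrange that $\alpha|_Y=0$.
\end{lem}

\begin{proof}
Up to isomorphism there are countably many $X$-schemes that are smooth and affine over $k$ (and that kill $\alpha$, in the second case). List them as $U_1,U_2,\dots$. By (T), every point of $X$ with values in a test ring lifts to some $U_j$.

Suppose that no finite union of the $U_j$ is a t-cover. For each $m$, choose a test ring $V_m$ and a point $x_m\in X(V_m)$ that lifts to none of $U_1,\dots,U_m$. A non-principal ultraproduct $V$ of the $V_m$ is a test ring, and the $x_m$ define a point of $X(V)$. This point lifts to some $U_j$. By \L o\'s's theorem, infinitely many $x_m$ lift to $U_j$, a contradiction.
\end{proof}

The usual coskeleton construction \cite[6.2]{De} now gives, for every $X$, a hypercover $Y_\bullet\to X$ for t-covers with all $Y_m$ smooth. We call this a \emph{smooth hypercover}. The smooth t-cover $Y_0$ can be prescribed. Any two smooth hypercovers have a common refinement, and they can be chosen compatibly with a given morphism of schemes. For each test ring $V$, the map $Y_\bullet(V)\to X(V)$ is a trivial Kan fibration.

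\begin{lem}\label{l:stalk}
Let $V$ be a test ring with fraction field $K$, and let $X$ be any scheme.
\begin{enumerate}
\item[(a)] For a smooth hypercover $Y_\bullet\to X$, the map $\Zt(Y_\bullet)(V)\to\Zt(X)(V)$ is a quasi-isomorphism.
\item[(b)] $\ze(X,0)(V)=Z_0(X_K)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (T), passing to generic fibres embeds both $\Zt(X)(V)$ and $\ze(X,0)(V)$ in $Z_0(X_K)$. Let $G_K$ be the absolute Galois group of $K$, and $\bar V$ the integral closure of $V$ in $\bar K$. As $K$ is perfect, $Z_0(X_K)=\Z[X(\bar K)]^{G_K}$. We claim that
\begin{equation}\label{e:stalk}
\Zt(X)(V)=\Z[X(\bar V)]^{G_K}.
\end{equation}
The inclusion $\subset$ follows from the valuative criterion for finite morphisms.

Conversely, let $x\in X_K$ be a closed point whose geometric points lie in $X(\bar V)$. Its closure in $X_V$ is integral over $V$, of finite type and torsion-free. So it is finite and free over $V$. It descends to a finite flat closed subscheme of $X_B$ for some smooth subalgebra $B\subset V$. The cycle of this subscheme maps to $[x]$. This proves \eqref{e:stalk}.

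For each open subgroup $H\subset G_K$, the ring $\bar V^H$ is a test ring. So $Y_\bullet(\bar V)\to X(\bar V)$ is a trivial Kan fibration on $H$-fixed points. By lifting one orbit of simplices at a time, we see that it is a $G_K$-equivariant simplicial homotopy equivalence. Applying $\Z[-]^{G_K}$ gives (a).

For proper $X$, (b) follows from \eqref{e:stalk}, since $\ze(X,0)=\Zt(X)$ and $X(\bar V)=X(\bar K)$. In general, surjectivity in (b) follows by restricting cycles from a compactification.
\end{proof}

\begin{lem}\label{l:cdh}
For a smooth hypercover $Y_\bullet\to X$, the complex $\Hom(w(Y_\bullet),\Z/n)$ computes $H^*_\cdh(X,\Z/n)$.
\end{lem}

\begin{proof}
The $q$-power Frobenius is a natural endomorphism of all $k$-schemes. So it acts naturally on all cdh sheaves, and it acts as the identity on the constant sheaf $\Z/n$. On an injective resolution of $\Z/n$ it is therefore homotopic to the identity. Thus Frobenius acts as the identity on $H^*_\cdh(X,\Z/n)$.

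Let $\Z[X]^\pf$ be the colimit under Frobenius of the free abelian cdh sheaf on $X$. By the previous paragraph,
\[
\mathrm{RHom}(\Z[X]^\pf,\Z/n)\cong R\Gamma_\cdh(X,\Z/n).
\]
Henselian valuation rings give a conservative family of points for the cdh topology \cite{GK}. The stalk of $\Z[X]^\pf$ at such a ring $V$ is $\Z[X(V^\pf)]$, and the perfection $V^\pf$ is a test ring. So $\Z[Y_\bullet]^\pf\to\Z[X]^\pf$ is a quasi-isomorphism. Hence $R\Gamma_\cdh(-,\Z/n)$ satisfies descent for $Y_\bullet\to X$. Now apply (E) to each $Y_m$.
\end{proof}

\begin{prop}\label{p:weight}
{\rm(a)} For every $X$, the group $H^W_a(M(X),\Z/n)$ is finite and naturally isomorphic to $H^a_\cdh(X,\Z/n)^\vee$.

{\rm(b)} For $Z\subset X$ closed with complement $U$, the functor $W(-)/n$ kills the total complex of $M^c(Z)\to M^c(X)\to M^c(U)$.
\end{prop}

\begin{proof}
Let $\mathcal N\subset\PST$ consist of the presheaves that vanish on all test rings. It is a Serre subcategory closed under direct sums. Let $F\in\mathcal N$ and $\alpha\in F(X)$, with $X$ smooth. By Lemma~\ref{l:tcover}, there is a smooth hypercover with $\alpha|_{Y_0}=0$. Let $E$ be the augmented complex $\Zt(Y_\bullet)\to\Zt(X)$.

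The homology of $E$ lies in $\mathcal N$ by Lemma~\ref{l:stalk}(a). The dual of $W(E)/n$ is acyclic, by Lemma~\ref{l:cdh} and by (E) for $X$. So Lemma~\ref{l:shift} shows that $W(-)/n$ kills every complex that is acyclic on all test rings.

Now let $X$ be arbitrary, with a smooth hypercover $Y_\bullet$. By Lemma~\ref{l:stalk}(a) we get $W(M(X))/n\cong w(Y_\bullet)/n$, a complex of finite groups. So (a) follows from Lemma~\ref{l:cdh}. Naturality follows by choosing compatible hypercovers.

By Lemma~\ref{l:stalk}(b), the complex $0\to\ze(Z,0)\to\ze(X,0)\to\ze(U,0)\to0$ is acyclic on test rings. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
(1) Put $Q'(X)=\bigl((\Phi M^c(X))(k)/n\bigr)[1]$. By \eqref{e:B}, we have $Q'(X)\cong W(M^c(X))/n$. By Proposition~\ref{p:weight}(b), $Q'$ has localization triangles.

The inclusion of equidimensional cycles in Bloch's complex gives a map $Q'(X)\to Q(X)$. It commutes with proper push-forward and with restriction to open subschemes. By (S) it is a quasi-isomorphism for affine irreducible $X$. By localization and noetherian induction, it is a quasi-isomorphism for all $X$. With \eqref{e:KH} this gives
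\[
KH_a(X,\Z/n)\cong H^W_a(M^c(X),\Z/n).
\]
For proper $X$ we have $M^c(X)=M(X)$, and Proposition~\ref{p:weight}(a) applies. Finiteness for general $X$ follows by compactification and localization.

(2) Combine (1) with \eqref{e:les} and \eqref{e:KH}.

(3) Fix a normal projective model $X$ of $K$. Let $X_\lambda$ run over the normal projective models dominating $X$. Their limit is the Riemann--Zariski space $R$ of $K/k$. It is an irreducible spectral space whose local rings are the valuation rings of $K/k$. The colimit of the spectral sequences comparing Zariski and cdh cohomology of the $X_\lambda$ has the form
\[
H^i(R,\mathcal H^j)\Longrightarrow\colim_\lambda H^{i+j}_\cdh(X_\lambda,\Z/n).
\]
The stalk of $\mathcal H^j$ at a valuation ring $V$ is the colimit of the groups $H^j_\cdh(\Spec B,\Z/n)$ over the finitely generated subalgebras $B\subset V$. Since Frobenius acts as the identity on these groups, the colimit does not change when $V$ is replaced by $V^\pf$. By (T) and (E), we get $\mathcal H^j=0$ for $j>0$, and $\mathcal H^0=\Z/n$. A constant sheaf on an irreducible space is flasque. As $d\ge1$, it follows that
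\[
\colim_\lambda H^d_\cdh(X_\lambda,\Z/n)=0.
\]
The group $H^d_\cdh(X,\Z/n)$ is finite, so its pull-back to some $X'=X_\lambda$ is zero. By (1), the push-forward $KH_d(X',\Z/n)\to KH_d(X,\Z/n)$ is zero. But this map is an inclusion of subgroups of $H^{d+1}_\et(K,\Z/n(d))$. Hence $KH_d(X',\Z/n)=0$, which is the assertion.
\end{proof}

For smooth proper $X$, part (1) gives a second proof of Theorem~\ref{C} that does not use motivic Poincar\'e duality.

\end{document}
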